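\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{claim}{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{\bf\Large Arc-disjoint directed cycles in regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Alon, McDiarmid and Molloy conjectured in 1996 that every $d$-regular digraph contains $\binom{d+1}{2}$ arc-disjoint directed cycles. This is the arc-disjoint counterpart of the Bermond--Thomassen conjecture. We prove it for all digraphs on at least $n_0$ vertices, where $n_0$ is an absolute constant. In particular, it holds for every sufficiently large $d$, and it has at most finitely many counterexamples. The bound is attained for every order and every degree. We also prove the fractional version of the conjecture without any exception.
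\end{abstract}

\section{Introduction}

A {\it digraph\/} in this paper is finite and has no loops or parallel arcs, but it may contain {\it digons\/}, i.e., cycles with two arcs. A {\it multidigraph\/} may have loops and parallel arcs. Paths, trails and cycles are always directed. Undefined terms follow \cite{BJG}.

A multidigraph $D$ is {\it balanced\/} if $d^+(v)=d^-(v)$ for each vertex $v$, and {\it $d$-regular\/} if $d^+(v)=d^-(v)=d$ for each vertex $v$. For $S\subseteq V(D)$, let $\partial(S)$ be the number of arcs leaving $S$. If $D$ is balanced, this is also the number of arcs entering $S$. We write $\nu(D)$ for the maximum number of arc-disjoint cycles in $D$. Its fractional version $\nu^*(D)$ is the maximum total weight of a nonnegative weighting of the cycles in which the cycles through each arc weigh at most $1$ together.

How many disjoint cycles does a degree condition force? Li, Broersma and Zhang \cite{LBZ} studied this question for properly colored cycles in edge-colored complete graphs. They showed that one form of it is equivalent to the following conjecture for multi-partite tournaments.

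\begin{conjecture}[Bermond and Thomassen \cite{BT}]\label{con:BT}
Every digraph with minimum out-degree at least $2k-1$ contains $k$ vertex-disjoint cycles.
\end{conjecture}

The cases $k=2$ and $k=3$ were settled in \cite{Tho} and \cite{LPS}. Alon \cite{Alon} proved that out-degree $64k$ suffices, Buci\'c \cite{Buc} lowered this to $18k$, and Bang-Jensen, Wang and Wang \cite{BWW} recently obtained $(2+o(1))k$ by rounding fractional packings. Our subject is the companion problem for arc-disjoint cycles.

\begin{conjecture}[Alon, McDiarmid and Molloy \cite{AMM}]\label{con:AMM}
Let $D$ be a $d$-regular digraph. Then $\nu(D)\geq\binom{d+1}{2}$.
\end{conjecture}

In \cite{AMM} this is verified for $d\leq 3$, and $\nu(D)\geq cd^2$ is proved for a small constant $c>0$. Deleting the arcs of vertex-disjoint cycles lowers each out-degree by at most one. In this way Alon \cite{Alon} obtained the constant $1/128$, and the theorem of \cite{BWW} gives $\nu(D)\geq(1/4-o(1))d^2$. This is the best bound we know of. Even Conjecture~\ref{con:BT} itself would give only about half of the required cycles by this route.

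We begin with a symmetry of the problem.

\begin{observation}\label{obs:comp}
A regular digraph satisfies Conjecture~\ref{con:AMM} if and only if its complement does.
\end{observation}
\begin{proof}
Some maximum family of arc-disjoint cycles contains all digons. Indeed, if the arcs of a digon lie in two cycles of the family, then the other arcs of these cycles form a closed trail, and if only one cycle uses an arc of the digon, then the digon can replace it. Let $D$ be $d$-regular on $n$ vertices, and let $d'=n-1-d$. After their digons are deleted, $D$ and its complement $\overline D$ are converses of each other. So $\nu(D)-\nu(\overline D)$ is the difference between their numbers of digons, which is $n(d-d')/2=\binom{d+1}{2}-\binom{d'+1}{2}$.
\end{proof}

Our main result settles Conjecture~\ref{con:AMM} apart from finitely many digraphs.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that, for every $d$, every $d$-regular digraph on at least $n_0$ vertices contains $\binom{d+1}{2}$ arc-disjoint cycles.
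\end{theorem}

In particular, the conjecture holds for all $d\geq n_0$. We do not compute $n_0$, and the digraphs of smaller order remain open. The next section states the results on which Theorem~\ref{thm:main} rests, and Section~\ref{sec:main} deduces the theorem from them. The following standard example shows that the bound is tight for every order and degree.

\begin{example}\label{ex:circ}
For $n>d$, let $C_n^d$ be the digraph on $\Z_n$ with the arcs $(i,i+j)$ for $1\leq j\leq d$. It is $d$-regular. Every cycle uses one of the $\binom{d+1}{2}$ arcs that pass the gap between $0$ and $1$. Hence $\nu(C_n^d)\leq\binom{d+1}{2}$.
\end{example}

\section{Additional results related to Conjecture \ref{con:AMM}}

For tournaments, Theorem~\ref{thm:main} and Example~\ref{ex:circ} read as follows.

\begin{cor}
Every regular tournament on $n\geq n_0$ vertices contains $(n^2-1)/8$ arc-disjoint cycles, and this is best possible.
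\end{cor}

The fractional version of Conjecture~\ref{con:AMM} needs no assumption on the order.

\begin{theorem}\label{thm:frac}
Let $D$ be a balanced digraph on $n$ vertices. Then $\nu^*(D)\geq\frac1n\sum_{v}\binom{d^+(v)+1}{2}$.
\end{theorem}

If $D$ has $m$ arcs, this bound is at least $m^2/2n^2+m/2n$. Huang et al.\ \cite{HMSSY} proved the latter bound for the size of a smallest feedback arc set, which is at least $\nu^*(D)$.

The next result deals with bounded degrees.

\begin{theorem}\label{thm:bounded}
For each fixed $d$, Conjecture~\ref{con:AMM} holds for all $d$-regular digraphs of sufficiently large order.
\end{theorem}

For large degrees, we first show that a counterexample resembles $C_n^d$ everywhere.

\begin{definition}
Let $d$ be given, and let the vertices of a digraph be ordered cyclically (labelled by $\Z_n$, $n>d$) or linearly (labelled by $1,\ldots,n$). A pair of vertices $(i,i+j)$ with $1\leq j\leq d$ is a {\it standard pair\/}. It is a {\it standard arc\/} if it is an arc, and a {\it missing pair\/} otherwise. A {\it window\/} is a set of $d$ consecutive vertices.
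\end{definition}

\begin{theorem}\label{thm:structure}
For every $\eps>0$, the following holds for all large $d$. Let $D$ be a $d$-regular digraph on $n\geq 2d+1$ vertices with $\nu(D)\leq\binom{d+1}{2}$. Then $V(D)$ has a cyclic order such that\\
$(a)$ each window is incident with at most $\eps d^2$ missing pairs;\\
$(b)$ $\partial(I)\leq(1/2+\eps)d^2$ for each interval $I$.
\end{theorem}

For such digraphs we prove an exact packing result. Throughout, $\alpha=10^{-3}$.

\begin{definition}\label{def:ring}
A {\it $\delta$-ring\/} of width $d$ is a balanced multidigraph $G$ on $\Z_n$, with $n\geq1.9d$, whose arcs are divided into {\it standard\/} arcs, which are distinct standard pairs, and {\it extra\/} arcs, which are arbitrary. A standard pair is missing if it is not a standard arc. We require that each vertex is incident with at most $\delta d$ extra arcs and at most $\delta d$ missing pairs. The {\it length\/} of an arc $(x,y)$ is the integer in $(-\alpha d,n-\alpha d]$ that is congruent to $y-x$ modulo $n$. The {\it winding number\/} $w(G)$ is the total length of the arcs divided by $n$.
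\end{definition}

As $G$ is balanced, $w(G)$ equals the number of arcs passing any given gap forwards minus the number passing it backwards.

\begin{theorem}\label{thm:ring}
There is a constant $\delta_0>0$ such that, for all large $d$, every $\delta_0$-ring $G$ of width $d$ satisfies $\nu(G)\geq\min\{w(G),\binom{d+1}{2}\}$.
\end{theorem}

Theorem~\ref{thm:frac} is proved in Section~\ref{sec:lemmas}, Theorems~\ref{thm:bounded} and~\ref{thm:ring} in Section~\ref{sec:ring}, and Theorem~\ref{thm:structure} in Section~\ref{sec:structure}.

\section{Terminology and Lemmas}\label{sec:lemmas}

The notation $o(\cdot)$ refers to $d\to\infty$ with the other named constants fixed. The constants in $O(\cdot)$ are absolute. To {\it lift\/} a trail is to replace its arcs by one arc from its first vertex to its last. Lifting preserves balance and does not increase $\nu$.

Besides the theorems of Menger and K\"onig, we use the following five results.

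\begin{lemma}[Nutov and Yuster \cite{NY}]\label{lem:NY}
For each $\eps>0$ and all large $n$, every digraph $D$ on $n$ vertices satisfies $\nu^*(D)-\nu(D)\leq\eps n^2$.
\end{lemma}

\begin{lemma}[Fox, Keevash and Sudakov \cite{FKS}]\label{lem:FKS}
Let $r\geq3$. A digraph on $n$ vertices with no cycle of at most $r$ arcs can be made acyclic by deleting at most $400n^2/r^2$ arcs.
\end{lemma}

\begin{lemma}[Reed, Robertson, Seymour and Thomas \cite{RRST}]\label{lem:RRST}
For each $k$ there is an $f$ such that every digraph $D$ with $\nu(D)<k$ can be made acyclic by deleting at most $f$ arcs.
\end{lemma}

This is the vertex version of their theorem, applied to the line digraph. The next statement is the induced removal lemma for digraphs.

\begin{lemma}[see Austin and Tao \cite{AT}]\label{lem:removal}
For each finite family $\mathcal F$ of digraphs and each $\eps>0$ there is an $\eta>0$ with the following property. If a digraph of large order $n$ has at most $\eta n^{|V(F)|}$ induced copies of each $F\in\mathcal F$, then by adding and deleting at most $\eps n^2$ arcs we can obtain a digraph with no such copies.
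\end{lemma}

\begin{lemma}[Bang-Jensen \cite{BJ}; see Chapter 2 of \cite{BJG}]\label{lem:round}
Let $D$ be a connected digraph without digons in which all in- and out-neighborhoods induce transitive tournaments. Then $V(D)$ has a cyclic order in which the out-neighbors of each vertex $v$ are the $d^+(v)$ vertices following $v$.
\end{lemma}

A {\it fork\/} consists of a vertex $v$ and two nonadjacent vertices that are both in $N^+(v)$ or both in $N^-(v)$. A {\it cone\/} consists of a vertex $v$ and an induced directed triangle in $N^+(v)$ or in $N^-(v)$. The following lemma, with $G=H=D$, proves Theorem~\ref{thm:frac}. Its telescoping sum is modelled on Kac's formula for return times.

\begin{lemma}\label{lem:frac}
Let $G$ be a balanced multidigraph, and let $H\subseteq G$ be a digraph with vertex set $S$ whose in- and out-degrees are at most $d$. Put
$$X^{\pm}=|S|\,\nu^*(G)-\sum_{v\in S}\binom{d_H^{\pm}(v)+1}{2}.$$
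Then $X^+,X^-\geq0$, and $H$ has at most $3(X^++X^-)$ forks and at most $3d(X^++X^-)$ cones.
\end{lemma}
\begin{proof}
By linear programming duality, there are weights $\omega\geq0$ on the arcs of $G$, with sum $\nu^*(G)$, such that each cycle weighs at least $1$. Then each closed walk also weighs at least $1$. The components of $G$ are strongly connected. For $u$ and $x$ in one component with an arc, let $\rho(u,x)$ be the least weight of a walk from $u$ to $x$ with at least one arc.

For an arc $e$ from $u$ to $v$ and a vertex $x\in S$ in the same component, put
$$r(e,x)=\omega(e)+\rho(v,x)-\rho(u,x)\geq0.$$
Since $G$ is balanced, the terms with $\rho$ cancel in the sum over $e$. Thus $\sum_{e,x}r(e,x)\leq|S|\nu^*(G)$. For arcs $va$ and $vb$ of $H$ with $a\neq b$, we have
$$r(va,a)\geq\rho(a,a)\geq1,\qquad r(va,b)+r(vb,a)\geq\rho(a,b)+\rho(b,a)\geq1.$$
So $X^+\geq0$. More precisely, the excesses $\rho(a,b)+\rho(b,a)-1$ and all the terms $r(e,x)$ not displayed here have sum at most $X^+$. The same holds for the converse of $G$, with $X^-$.

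Consider the triples $(v,a,b)$ with $a\neq b$ such that $va$ and $vb$ are arcs of $H$ but $ba$ is not. Put
\begin{align*}
f(v,a,b)&=\omega(va)+\rho(a,b)+\rho(b,v)-1\\
&=\bigl[\rho(a,b)+\rho(b,a)-1\bigr]+\bigl[\rho(b,v)+\omega(va)-\rho(b,a)\bigr].
\end{align*}
The first bracket is an excess. Since $b\notin N_H^-(a)$, the second is one of the undisplayed terms for the converse. Hence $f\geq0$ and $\sum f\leq2X^++X^-$.

If $a,b\in N_H^+(v)$ are nonadjacent, then $f(v,a,b)+f(v,b,a)+2$ is the weight of three closed walks, so $f(v,a,b)+f(v,b,a)\geq1$. If $abca$ is an induced triangle in $N_H^+(v)$, then in the same way $f(v,a,b)+f(v,b,c)+f(v,c,a)\geq4-3=1$. Each triple lies in at most one such fork and at most $d$ such cones. In-neighborhoods are treated symmetrically.
\end{proof}

We next round this bound. Lemma~\ref{lem:NY} is useful only on $O(d)$ vertices, so we work with a nearly closed set of that size.

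\begin{lemma}\label{lem:local}
Fix $C$. Let $D$ be a balanced digraph with out-degrees at most $d$, and let $S$ be a nonempty set of at most $Cd$ vertices spanning at least $(1-\eta)d|S|$ arcs. Then\\
$(a)$ $\nu(D)\geq\nu(D-S)+(1/2-3\eta-o(1))d^2$;\\
$(b)$ if $\nu(D)\leq\binom{d+1}{2}$, then $D[S]$ has $O(\eta+o(1))d^2|S|$ forks and $O(\eta+o(1))d^3|S|$ cones.
\end{lemma}
\begin{proof}
Delete the arcs of $\nu(D-S)$ arc-disjoint cycles of $D-S$. Partition the remaining arcs outside $D[S]$ into cycles and paths so that no vertex both starts and ends a path. Discard the cycles and lift the paths. We call the resulting arcs {\it wires\/}. Their ends lie in $S$, and a vertex $h$ is the head of $\max\{d^+_{D[S]}(h)-d^-_{D[S]}(h),0\}$ wires. So there are at most $\eta d|S|$ wires.

We now remove parallel arcs. Fix a small $\theta>0$. Independently at each vertex $h$, choose a random injection from the wires entering $h$ to the arcs of $D[S]$ leaving $h$, and lift each such pair to a new wire. At most $\theta Cd^2$ wires come from vertices $h$ with $d^+_{D[S]}(h)<\theta d$. Among the others, each wire is parallel to at most $1/\theta$ wires in expectation. By Markov's inequality we can make the choice so that, apart from at most $2\theta Cd^2$ {\it exceptional\/} wires, all multiplicities are at most $M=\lceil\theta^{-2}\rceil+1$.

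At each vertex $t$, divide the nonexceptional wires leaving $t$ into at most $M$ classes without parallel wires. For each class create a new vertex. Make it the tail of the wires of this class, and the head of equally many arcs that entered $t$. The resulting multidigraph $G$ is balanced, and $\nu(G)\leq\nu(D)-\nu(D-S)$. It has at most $(M+1)Cd$ vertices. It becomes a digraph when we delete the exceptional wires and at most one loop at each vertex. As $\theta$ may be taken arbitrarily small, Lemma~\ref{lem:NY} allows us to assume that
$$\nu^*(G)\leq\nu(D)-\nu(D-S)+o(d^2).$$

Let $H$ consist of the unchanged arcs of $D[S]$. At most $2\eta d|S|$ arcs of $D[S]$ were changed. By convexity, $\sum_{v\in S}\binom{d_H^\pm(v)+1}{2}\geq(1/2-3\eta)d^2|S|$. Each changed arc lies in $O(d)$ forks and $O(d^2)$ cones of $D[S]$. Both statements now follow from Lemma~\ref{lem:frac}.
\end{proof}

The remaining lemmas construct trails. A {\it request\/} is an interval $[x,y]$ of integers, read modulo $n$ in a cyclic order. A trail {\it serves\/} it if it runs from $x$ to $y$ along standard arcs $(i,i+j)$ whose steps $j$ add up to $y-x$.

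\begin{lemma}\label{lem:link}
For all $\beta,\eps\in(0,1]$ there is an $\eta>0$ such that the following holds for large $d$. Consider a cyclically or linearly ordered digraph on $n$ vertices with at most $\eta d$ missing pairs at each vertex. Let a list of requests $[x,y]$ with $\beta d\leq y-x\leq2n$ be given, such that each vertex is an end of at most $\eta d$ requests and lies in at most $\eta d^2$ requests. Then the requests can be served by arc-disjoint trails that use at most $\eps d$ arcs at each vertex in total.
\end{lemma}
\begin{proof}
We serve the requests one by one. Divide $[x,y]$ into $q\geq2$ equal parts of length between $\beta d/2$ and $3\beta d/4$, with division points $p_1,\ldots,p_{q-1}$. We choose the $i$-th inner vertex within distance $\beta d/10$ of $p_i$. We never choose a vertex that is {\it full\/}, i.e., has already been an inner vertex at least $\sqrt\eta\,d$ times.

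Each interval of candidates meets at most $2\eta d^2$ requests, and contains at most three inner vertices of each trail. So it contains $O(\sqrt\eta\,d)$ full vertices. Each vertex is incident with $O(\sqrt\eta\,d)$ used arcs and missing pairs. Thus, for small $\eta$, some candidate that is not full is joined from the previous vertex by an unused standard arc, and also to $y$ if $i=q-1$.
\end{proof}

Call a family of arc-disjoint paths {\it rearrangeable\/} if, for every bijection from their first arcs to their last arcs, their union can be partitioned into paths that realize this bijection.

\begin{observation}\label{obs:close}
If a balanced multidigraph $G$ contains a rearrangeable family of $F$ paths, then $\nu(G)\geq F$.
\end{observation}
\begin{proof}
By balance, the arcs outside the family contain $F$ arc-disjoint paths, possibly trivial, from the $F$ ends to the $F$ starts in some order. Rearrange the family to match this order. We obtain $F$ arc-disjoint closed trails.
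\end{proof}

The next lemma embeds a version of the classical rearrangeable networks of Clos and Bene\v{s} (see \cite{Benes}).

\begin{lemma}\label{lem:sort}
There are an integer $L\geq 10$ and a constant $\delta_1>0$ such that the following holds for large $d$. Let $1,\ldots,m$, with $m=Ld$, be vertices of a balanced multidigraph $G$. Suppose that each of them is in at most $\delta_1d$ missing pairs, and that the arcs incident with $d+1,\ldots,m-d$ are distinct standard pairs. Let $F$ be the number of standard arcs from $[1,d]$ to $[d+1,m]$. Then $\nu(G)\geq F$.
\end{lemma}
\begin{proof}
For $d\leq t\leq m-d$, let $E_t$ be the set of standard arcs from $[1,t]$ to $[t+1,m]$. By balance $|E_t|=F$, and $d^2/3\leq F\leq d^2$. Put $s=\lfloor F^{1/3}\rfloor$.

First we find $15$ partitions of $\{1,\ldots,F\}$ into parts of size at most $s$ such that every permutation is a product of $15$ permutations, the $i$-th of which preserves each part of the $i$-th partition. By K\"onig's edge-coloring theorem, a permutation of a product $X\times Y$ can be carried out in three rounds that change only the first, only the second, and only the first coordinate. Using this twice, a permutation of $\{1,\ldots,s\}^3$ takes five rounds, each changing one prescribed coordinate. Write $\{1,\ldots,F\}=A\cup B$ with $|A|=|B|=s^3$, so that $|B\setminus A|\leq|A\cap B|$. A permutation of $A$ brings into $B$ all elements destined for $B\setminus A$, a permutation of $B$ puts them in place, and a permutation of $A$ does the rest. This gives the partitions.

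Fix a small $\gamma>0$, and divide the parts of each partition into at most $3/\gamma$ {\it batches\/} of at most $\gamma d^2$ elements. We build $F$ paths from left to right, numbered by their first arcs, which form $E_d$. Suppose that they have been built up to $E_t$. We extend them to $E_{t+4d}$ so that, for each part in the next batch, the paths of that part have a common vertex.

Let $Z$ be the set of vertices at which at least $\sqrt\gamma\,d$ paths of the batch currently end. Then $|Z|\leq\sqrt\gamma\,d$. By balance, we can extend the paths of the batch that end in $Z$ until they first leave $Z$. Now all paths of the batch end in $(t,t+2d]\setminus Z$, at most $2\sqrt\gamma\,d$ of them at each vertex, and no arc inside $(t,t+4d]\setminus Z$ has been used. Assign to each part a target in $(t+3d,t+4d]$, so that each target receives at most $\gamma d+s$ paths. If $\gamma$ and $\delta_1$ are small, Lemma~\ref{lem:link}, applied to the ordered set $(t,t+4d]\setminus Z$, leads all these paths to their targets. By balance, the unused arcs then extend all $F$ paths to $E_{t+4d}$.

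With $L=\lceil180/\gamma\rceil+2$ there is room for all batches, in order, and we finish at $E_{m-d}$. Paths with a common vertex can exchange their continuations arbitrarily. Hence the family is rearrangeable, and Observation~\ref{obs:close} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}
Suppose that there is a sequence of counterexamples $D$ whose orders $n$ tend to infinity. By Observation~\ref{obs:comp} we may assume that $n\geq2d+1$, and by Theorem~\ref{thm:bounded} that $d\to\infty$. Fix a constant $\delta>0$ that is sufficiently small compared with $\delta_0$ and $\alpha$. We turn $D$ into a ring and compute its winding number.

Take the order of Theorem~\ref{thm:structure}, with $\eps\to0$. Let $V_0$ be the set of vertices in at most $\sqrt\eps\,d$ missing pairs. Each window contains $o(d)$ vertices outside $V_0$. So, in the order induced on $V_0$, each vertex is in $o(d)$ missing pairs, and all but $o(d)$ of its arcs are standard arcs of $D[V_0]$.

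Say that an arc at a vertex $v$ {\it fits\/} a gap of a cyclic order if it goes from $v$ to one of the $d$ vertices after the gap, or to $v$ from one of the $d$ vertices before it. Let $V_1$ be the set of vertices outside $V_0$ all but at most $\delta d$ of whose arcs fit one gap of $V_0$, and insert each of them in such a gap. Put
$$R=V_0\cup V_1,\qquad r=|R|,\qquad T=V(D)\setminus R.$$
Each inserted vertex has at least $d$ arcs to or from nearby vertices of $V_0$, and each vertex of $V_0$ has $o(d)$ neighbors outside $V_0$. Hence each window of $R$ contains $o(d)$ vertices of $V_1$. Therefore, for every $v\in T$ and every gap of $R$, at least $\delta d/2$ arcs at $v$ do not fit the gap. Also $r=(1-o(1))n$.

\begin{claim}\label{c:T}
$T$ spans $o(d|T|)$ arcs.
\end{claim}
\begin{proof}
We use the original order of $V(D)$. If an interval and its complement both have at least $d$ vertices, then $(1/2-o(1))d^2$ arcs of $D[V_0]$ leave it. So there is a $\xi=o(1)$ such that at most $\xi d^2$ arcs of $D[T]$ leave each such interval, and each window has at most $\xi d$ vertices of $T$. We let $\xi$ tend to $0$ slowly. The claim is clear if $|T|\leq3\sqrt\xi\,d$. Otherwise, divide the order into at least two intervals, each with between $\sqrt\xi\,d$ and $3\sqrt\xi\,d$ vertices of $T$. They contain at most $3\sqrt\xi\,d|T|$ arcs of $D[T]$, and at most $\sqrt\xi\,d|T|$ such arcs run between them.
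\end{proof}

Identify $R$ with $\Z_r$, and define lengths as in Definition~\ref{def:ring}. Let $g$ be the number of digons of $D[R]$, and let $H$ be obtained from $D[R]$ by deleting their arcs. Since $r\geq(2-o(1))d$, all but $o(d)$ of the digons at a vertex contain a nonstandard arc. Thus the number of missing pairs and nonstandard arcs of $H$ at a vertex is $o(d)$ on $V_0$ and $O(\delta d)$ on $V_1$.

Call an arc of negative length {\it backward\/}. For $v\in R$, let $c(v)$ be the number of backward arcs of $H$ entering $v$ minus the number leaving $v$. Then $c(v)=o(d)$ on $V_0$ and $|c(v)|\leq2\delta d$ on $V_1$. The {\it corrected length\/} of an arc from $x$ to $y$ is its length plus $c(y)-c(x)$. In a balanced multidigraph on $R$, the lengths and the corrected lengths have the same sum. Call a directed triangle of $H$ {\it flat\/} if its lengths add up to $0$, and let $\tau$ be the number of flat triangles.

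\begin{claim}\label{c:count}
The corrected lengths of the arcs of $H$ add up to at least $\sum_{v\in R}\binom{d_H^+(v)+1}{2}-3\tau$.
\end{claim}
\begin{proof}
Unroll $H$ to a periodic digraph on $\Z$, in which an arc of length $\ell$ goes from $x$ to $x+\ell$. All counts below are per period. Define a tournament $\prec$ on $\Z$: for $x<y$, let $y\prec x$ if $yx$ is an arc, and $x\prec y$ otherwise. As $H$ has no digon, $x\prec y$ for every arc $xy$. The number $x+c(x)$ is the rank of $x$ in this tournament, in the sense that for $x\prec y$,
$$y+c(y)-x-c(x)=1+|\{z:x\prec z\prec y\}|-|\{z:y\prec z\prec x\}|.$$
We sum this over all arcs $xy$. Let $M$ be the number of nonadjacent pairs $x<z$ with $z-x<2\alpha d$.

Each pair of out-neighbors of a vertex $x$ contributes $1$ to the second term. Each of the $M$ pairs $x<z$ contributes at least $d/2$ more, since $x$ has at least $d/2$ out-neighbors beyond $z+\alpha d$. So the first two terms add up to at least $\sum_v\binom{d_H^+(v)+1}{2}+Md/2$.

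The third term counts cyclic triangles of $\prec$, each at most three times. Such a triangle has diameter less than $2\alpha d$. Either it is a flat triangle, or it contains one of the $M$ pairs. So the third terms add up to at most $3\tau+12\alpha dM\leq3\tau+Md/2$.
\end{proof}

\begin{claim}\label{c:flat}
$H$ has $N\geq3\tau/r$ arc-disjoint flat triangles such that each vertex of $V_0$ is in $o(d)$ of them, and each vertex of $V_1$ is in $O(\delta d)$ of them.
\end{claim}
\begin{proof}
Let $\tau(v)$ be the number of flat triangles containing $v$. Each arc is in at most $4\alpha d$ flat triangles, each flat triangle has a backward arc, and each window spans $o(d^2)$ backward arcs. Hence $\tau(v)=o(d^2)$ on $V_0$ and $\tau(v)\leq9\alpha\delta d^2$ on $V_1$.

Take a maximal family of arc-disjoint flat triangles in which each vertex $v$ is used at most $\lceil\tau(v)/\alpha d\rceil$ times, and let $N$ be its size. Each flat triangle shares an arc with the family, or contains a vertex that has reached its limit. So $\tau\leq12\alpha dN+3\alpha dN\leq rN/3$.
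\end{proof}

Next we lift the arcs at $T$. We call some of the lifted arcs {\it critical\/}. A critical arc has both ends in $V_0$, and its head precedes its tail by some distance $j$ with $\delta^3d\leq j<\alpha d$. We give it the length $r-j$ instead of $-j$.

\begin{claim}\label{c:lift}
The arcs incident with $T$ can be partitioned into cycles inside $T$ and trails with both ends in $R$ and all inner vertices in $T$, so that the corrected lengths of the lifted trails add up to at least $(1+\delta^2/50)d^2|T|$.
\end{claim}
\begin{proof}
By Claim~\ref{c:T}, all but $o(|T|)$ vertices $v\in T$ have $m=(1-o(1))d$ in-neighbors and equally many out-neighbors in $R$. Fix such a vertex $v$ and these neighbors. Choose a gap and number $R$ as $1,\ldots,r$ from it, so that every initial segment contains at least as many of the out-neighbors as of the in-neighbors. For this it suffices to start after a minimum of the partial sums. The out-neighbors $y_1<\dots<y_m$ and the in-neighbors $x_1<\dots<x_m$ then satisfy $y_i\leq x_i$.

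Put $s=\lceil\delta^3d\rceil$, and consider the paths $x_{i+s}vy_i$ for $1\leq i\leq m-s$. Note that $x_{i+s}-y_i\geq s$. If $x_{i+s}-y_i<\alpha d$, then both ends are within distance $\alpha d$ of all of $y_i,\ldots,y_{i+s}$. All such ends are covered by $O(\delta^{-3})$ windows, so only $o(d)$ of these paths have an end in $V_1$. Drop these $o(d)$ paths and lift all the others. Declare critical those with $x_{i+s}-y_i<\alpha d$. We obtain $m'\geq(1-2\delta^3)d$ arcs, of lengths $y_i+(r-x_{i+s})$.

The numbers $y_i$ used here are distinct nonnegative integers, and so are the numbers $r-x_{i+s}$. At least $\delta d/2$ arcs at $v$ do not fit the chosen gap, so one of the two lists has $j\geq\delta d/5$ entries that are at least $d$. That list has sum at least $\binom{m'}{2}+j^2$. Thus the total length is at least $(1+\delta^2/25-5\delta^3)d^2$.

If at most $\delta^2d$ of the ends lie in $V_1$, then the correction costs at most $3\delta^3d^2$. Otherwise the total length is at least $3d^2$, because each window has only $o(d)$ vertices of $V_1$, and the correction costs at most $4\delta d^2$. In both cases the corrected total for $v$ is at least $(1+\delta^2/30)d^2$.

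The unused arcs at $T$ are balanced at each vertex of $T$. They split into cycles inside $T$ and at most $3\delta^3d|T|$ trails with ends in $R$. Lift these trails too, and give them their usual lengths. Each has corrected length at least $-d$, and the claim follows.
\end{proof}

Let $G$ consist of $H$ and the lifted arcs. It is balanced. Let $w$ be its total length divided by $r$. We have $\sum_{v\in R}(d-d_H^+(v))\leq2g+d|T|$, and lowering an out-degree by one lowers $\binom{d^++1}{2}$ by at most $d$. So Claims~\ref{c:count}--\ref{c:lift} give
$$r(g+N+w)\geq r\binom{d+1}{2}+(r-2d)g+\frac{\delta^2}{50}d^2|T|.$$
If $r<2d$, then $2d-r\leq|T|$ and $g=o(d^2)$. Hence, in all cases,
\begin{equation}\label{eq:total}
g+N+w\geq\binom{d+1}{2}.
\end{equation}

Delete from $G$ the arcs of the $N$ flat triangles. This does not change the total length. In the order induced on $V_0$, each vertex is still in only $o(d)$ missing pairs. It is also an end of only $o(d)$ critical arcs, and each critical arc has its ends within distance $\alpha d$. Apply Lemma~\ref{lem:link} on $V_0$, with $\beta=\delta^3/2$ and $\eps=\delta$, to join the head of each critical arc to its tail. If there are $k$ critical arcs, we get $k$ arc-disjoint closed trails, each of total length $r$.

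Deleting them leaves an $O(\delta)$-ring with winding number $w-k$, in which the lifted arcs are regarded as extra. By Theorem~\ref{thm:ring} and (\ref{eq:total}),
$$\nu(D)\geq g+N+k+\min\left\{w-k,\binom{d+1}{2}\right\}\geq\binom{d+1}{2},$$
a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:bounded} and \ref{thm:ring}}\label{sec:ring}

\noindent{\bf Proof of Theorem \ref{thm:bounded}}

We may assume that $d\geq2$. Let $D$ be a counterexample of large order. By Lemma~\ref{lem:RRST}, it has a linear order with at most $f$ backward arcs, where $f$ depends only on $d$. Put $N=f!+d$. There is an interval $I$ of $N^f$ vertices that contains no end of a backward arc. By balance, the arcs incident with $I$ split into at most $f$ paths that start before $I$ and end after $I$.

Each subinterval $J$ defines an equivalence relation on these paths, generated by having a common vertex in $J$. Start with $J=I$, and divide $J$ into $N$ equal pieces. If some piece defines a strictly finer relation, replace $J$ by this piece and repeat. After at most $f-1$ replacements, all $N$ pieces define the same relation as $J$.

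Let $\mathcal K$ be the class of a path that meets $J$. Then $|\mathcal K|\geq2$, so $\mathcal K$ meets every piece. Consider the last $d$ vertices of $J$ that lie on paths of $\mathcal K$. Their $d^2$ out-arcs all lie on paths of $\mathcal K$. At most $\binom d2$ of these arcs join two of the $d$ vertices. The others leave $J$, and so lie on distinct paths. Hence $|\mathcal K|\geq\binom{d+1}{2}$.

In each piece, we may either do nothing or exchange the continuations of two paths of $\mathcal K$ at a common vertex. The transpositions available in one piece generate all permutations of $\mathcal K$. So the set of permutations that we can realize grows strictly with each piece, until it contains them all. Thus $\mathcal K$ is rearrangeable, and Observation~\ref{obs:close} gives a contradiction.\qed

\bigskip
\noindent{\bf Proof of Theorem \ref{thm:ring}}

To {\it cover\/} an arc $(x,y)$ of length $\ell$ is to serve the request $[y,y+n-\ell]$ and then delete the resulting closed trail. Note that $\alpha d\leq n-\ell\leq2n$. Deleting a closed trail of total length $n$ yields a cycle, preserves balance, and lowers the winding number by exactly $1$.

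Let $L$ and $\delta_1$ be as in Lemma~\ref{lem:sort}. Let $\eta_0$ be given by Lemma~\ref{lem:link} for $\beta=\alpha$ and $\eps=1$, and put $\eps_0=\min\{\delta_1,\eta_0/2\}$. Let $G$ be a $\delta$-ring, where $\delta$ is sufficiently small.

\medskip
\noindent{\bf Case 1.} $n\geq2Ld$.

Let $Z=\{1,\ldots,Ld\}$. At most $\delta Ld^2$ extra arcs have an end in $Z$. By Lemma~\ref{lem:link} we can cover all of them, leaving at most $\eps_0d$ missing pairs at each vertex. The winding number of the remainder is $F+J$, where $F$ is as in Lemma~\ref{lem:sort} and $J$ is the number of extra arcs that jump over all of $Z$. Note that $F\geq\binom{d+1}{2}-\eps_0d^2$.

By Lemma~\ref{lem:link} again, we cover $\min\{J,\lfloor\eta_0d^2\rfloor\}$ of these $J$ arcs. The trails used for this avoid $Z$. Lemma~\ref{lem:sort} then gives $F$ further cycles. So $\nu(G)\geq w(G)$ if $J\leq\eta_0d^2$, and $\nu(G)\geq\binom{d+1}{2}$ otherwise. Since $J\leq\delta dn$, we also record that
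\begin{equation}\label{eq:ring}
\nu(G)\geq w(G)\quad\text{if }2Ld\leq n\leq100Ld.
\end{equation}

\noindent{\bf Case 2.} $1.9d\leq n<2Ld$.

We reduce the width. Choose an integer $q$ with $0.52d\leq n/q\leq0.8d$. Then $3\leq q\leq4L$. For odd $h$, there are permutations $\pi_0,\ldots,\pi_{q-1}$ of $\{0,\ldots,h-1\}$ whose sum is the constant $q(h-1)/2$. Indeed, we can use the pairs $i$ and $h-1-i$, and, if $q$ is odd, one triple consisting of $i$, $(i+(h-1)/2)\bmod h$, and $3(h-1)/2$ minus these two.

For an integer $a$, the $h$ tuples $(a+jh+\pi_j(i))_{0\leq j<q}$ partition $[a,a+qh-1]$ and have equal sums. Choose $a$ so that this sum is $n-b$ with $0\leq b<q$, and add $b$ to the last entry of each tuple. Take the largest odd $h$ for which all entries are at most $d$. Put $d'=a-1$. Then $d'=2n/q-d+O(L)$, so $0.03d\leq d'\leq0.61d$. All entries are distinct, they include all but $O(L)$ of the integers in $(d',d]$, and each tuple has sum $n$.

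Each tuple is the sequence of steps of a cycle in $C_n^d$. The $n$ translates of these $h$ cycles are arc-disjoint, and they contain every standard pair whose length is an entry. Apply Lemma~\ref{lem:link}, with $d'$ in place of $d$, to the standard arcs of length at most $d'$, for two purposes at once. First, replace each missing pair on these cycles by a trail of the same length. Second, cover all extra arcs, and all standard arcs longer than $d'$ that are not on these cycles. Each vertex is an end of $O(\delta d+L)$ requests, and $n<2Ld$, so the lemma applies.

After deleting all these closed trails, each of total length $n$, we are left with a $\delta'$-ring of width $d'$. Here $\delta'$ can be made arbitrarily small by taking $\delta$ small and $d$ large. A bounded number of such reductions brings us into the range of (\ref{eq:ring}). Hence $\nu(G)\geq w(G)$.\qed

\setcounter{claim}{0}
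\section{Proof of Theorem \ref{thm:structure}}\label{sec:structure}

We recognize $C_n^d$ by its cuts, as follows.

\begin{observation}\label{obs:window}
Let $d$ be large in terms of $\eps$. Consider a linearly or cyclically ordered set of at least $2d$ vertices in a $d$-regular digraph. Suppose that each window $W$ has $\partial(W)\leq(1/2+\eps)d^2$ and spans at most $\eps d^2$ arcs that go against its order. Then each window is incident with $O(\sqrt\eps)d^2$ missing pairs.
\end{observation}
\begin{proof}
Each window spans at least $(1/2-2\eps)d^2$ forward arcs, and so contains at most $2\eps d^2$ missing pairs. The standard pairs $(i,i+j)$ with $j\leq(1-\sqrt\eps)d$ that meet a given window are contained in $O(1/\sqrt\eps)$ windows. Only $O(\sqrt\eps)d^2$ other standard pairs meet it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Consider a sequence of digraphs $D$ satisfying the hypothesis, with $d\to\infty$. It suffices to find the required orders along a subsequence. So we may assume that $n/d$ is bounded or tends to infinity. By Lemma~\ref{lem:local}$(a)$, for each fixed $C$ and each nonempty set $S$,
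\begin{equation}\label{eq:rest}
\text{if }|S|\leq Cd\text{ and }\partial(S)\leq\eta d|S|,\text{ then }\nu(D-S)\leq(3\eta+o(1))d^2.
\end{equation}

\medskip
\noindent{\bf Case 1.} $n/d$ is bounded.

Let $g_v$ be the number of digons at $v$. Delete all digons, and apply Theorem~\ref{thm:frac} and Lemma~\ref{lem:NY} to the rest. As $n\geq2d+1$,
$$\nu(D)\geq\sum_v\frac{g_v}{2}+\frac1n\sum_v\binom{d-g_v+1}{2}-o(d^2)\geq\binom{d+1}{2}+\frac{1}{2n}\sum_vg_v^2-o(d^2).$$
So $D$ has $o(d^2)$ digons. By Lemma~\ref{lem:local}$(b)$ with $S=V(D)$, it has $o(d^3)$ forks and $o(d^4)$ cones. By Lemma~\ref{lem:removal}, changing $o(d^2)$ arcs gives a digraph $D'$ with no digon, fork or cone. Lemma~\ref{lem:round} applies to each component of $D'$.

All but $o(d)$ vertices have out-degree $d+o(d)$ in $D'$, and these vertices lie in components of order at least $d/2$. Suppose that there are two such components, with vertex sets $S$ and $S'$. In $D$ we have $\partial(S)=o(d^2)$ and $\partial(S')=o(d^2)$. Then (\ref{eq:rest}) gives
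$$\nu(D)\leq\nu(D-S)+\nu(D-S')+\partial(S)=o(d^2),$$
contrary to the bound above. So one component contains all but $o(d)$ vertices. Take its cyclic order and insert the other vertices anywhere. Now $D$ differs from $C_n^d$ in $o(d^2)$ arcs, which gives $(a)$ and $(b)$.

\medskip
\noindent{\bf Case 2.} $n/d\to\infty$.

\begin{claim}\label{c:closed}
For all $\eta,K>0$ there is a $C$ such that every set $U$ with $|U|\geq Cd$ and $\partial(U)\leq Kd^2$ contains a nonempty set $S$ with $|S|\leq Cd$ and $\partial(S)\leq\eta d|S|$.
\end{claim}
\begin{proof}
Delete from $D[U]$ a maximal family of arc-disjoint cycles with at most $\eta|U|/4d$ arcs each. Since $\nu(D)\leq d^2$, at most $\eta d|U|/4$ arcs are deleted. By Lemma~\ref{lem:FKS}, the rest has a linear order with $O(d^2/\eta^2)$ backward arcs. By balance, each initial segment is left by at most $Kd^2+O(d^2/\eta^2)$ undeleted arcs of $D$. So each interval is left by at most $K'd^2$ undeleted arcs, where $K'$ depends only on $\eta$ and $K$. Put $C=5K'/\eta$, and divide $U$ into intervals with between $2K'd/\eta$ and $Cd$ vertices. Their values of $\partial$ add up to at most $\eta d|U|$, so one of them will do.
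\end{proof}

\begin{claim}\label{c:acyclic}
Fix $C$. If $|S|\leq Cd$, then $D[S]$ can be made acyclic by deleting $o(d^2)$ arcs.
\end{claim}
\begin{proof}
We have $\partial(V(D)\setminus S)\leq Cd^2$. For each $\eta>0$, Claim~\ref{c:closed} gives a set disjoint from $S$ to which (\ref{eq:rest}) applies. Hence $\nu(D[S])=o(d^2)$. Delete a maximal family of arc-disjoint cycles with at most $r$ arcs each and apply Lemma~\ref{lem:FKS}, where $r\to\infty$ slowly.
\end{proof}

Fix a small $\eps>0$. A {\it strip\/} is a linearly ordered set of $\lceil d/\eps\rceil$ vertices, each of which is in at most $\eps^2d$ missing pairs. A strip $S$ satisfies $\partial(S)\leq(1/2+O(\eps))d^2$.

\begin{claim}\label{c:strip}
There is a $C$ such that every set $U$ with $|U|\geq Cd$ and $\partial(U)\leq10d^2$ contains a strip.
\end{claim}
\begin{proof}
Choose $\theta$ small in terms of $\eps$, and $\eta$ small in terms of $\theta$. Take $S\subseteq U$ from Claim~\ref{c:closed}. By Claim~\ref{c:acyclic}, we can order $S$ so that the digraph $H$ of forward arcs contains all but $o(d^2)$ arcs of $D[S]$. Call $v\in S$ {\it good\/} if $d_H^+(v)\geq(1-\sqrt\eta)d$ and at most $\sqrt\eta\,d^2$ pairs in $N_H^+(v)$ are nonadjacent in $H$. By Lemma~\ref{lem:local}$(b)$, all but $O(\sqrt\eta)|S|$ vertices are good.

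A {\it successor\/} of a good vertex $v$ is a vertex whose position in $N_H^+(v)$ is between $\theta d$ and $2\theta d$, and which dominates all but at most $\theta d$ of the later vertices of $N_H^+(v)$. Each good vertex has at least $\theta d/2$ successors. Let $z_i$ be the number of vertices that do not start a sequence of $i+1$ good vertices, each a successor of the one before. As in-degrees are at most $d$, we have $z_{i+1}\leq z_0+2z_i/\theta$. So, for small $\eta$, there is such a sequence $v_0,\ldots,v_q$ with $q=\lceil2/(\eps\theta)\rceil$.

Put $W_i=N_H^+(v_i)$ and $W=\bigcup_iW_i$. Then
$$\partial(W_i)\leq(1/2+2\sqrt\eta)d^2\quad\text{and}\quad|W_i\cap W_{i+1}|\geq(1-4\theta)d.$$
Every $A\subseteq S$ with $(1-4\theta)d\leq|A|\leq d$ satisfies
$$\partial(A)\geq d|A|-\binom{|A|}{2}-o(d^2)\geq(1/2-9\theta^2)d^2.$$
Since $\partial$ is submodular, adding $W_{i+1}$ to $W_0\cup\dots\cup W_i$ increases $\partial$ by at most $10\theta^2d^2$. Hence $\partial(W)\leq(1/2+O(\theta/\eps))d^2$. The first $\lfloor\theta d\rfloor$ vertices of $W_i$ lie after $v_i$ and not after $v_{i+1}$, so $|W|\geq1.9d/\eps$. Also $|W|=O(d/\eps)$.

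By balance, each interval of $W$ is left by at most $\partial(W)+o(d^2)$ arcs. By Observation~\ref{obs:window}, $W$ has at most $\zeta d^2$ missing pairs, where $\zeta\to0$ as $\theta\to0$. Delete the at most $2\sqrt\zeta\,d$ vertices that are in more than $\sqrt\zeta\,d$ of them. In the order induced on the rest, each vertex is in $O(\sqrt\zeta)d$ missing pairs. Its first $\lceil d/\eps\rceil$ vertices form a strip.
\end{proof}

Fix a strip $S_0$, which exists by Claim~\ref{c:strip} with $U=V(D)$, and put $V'=V(D)\setminus S_0$. By (\ref{eq:rest}), $\nu(D[V'])=O(\eps)d^2$. For $X\subseteq V'$, let $b(X)$ be the number of arcs from $V'\setminus X$ to $X$. This function is submodular, and
\begin{equation}\label{eq:b}
\partial(X)\leq b(X)+(1/2+O(\eps))d^2.
\end{equation}
For a strip $S\subseteq V'$, let $A_S$ and $B_S$ be the windows just before and just after its middle. Among the sets $X$ with $A_S\subseteq X\subseteq V'\setminus B_S$, let $X_S$ minimize $b(X)$ and, subject to this, $|X|$.

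\begin{claim}\label{c:small}
$b(X_S)=O(\eps)d^2$.
\end{claim}
\begin{proof}
By Menger's theorem, $D[V']$ has $b(X_S)$ arc-disjoint paths from $B_S$ to $A_S$. Only $O(\eps)d^2$ arcs other than standard arcs of $S$ meet a vertex of $S$ outside its first and last windows. Each of our paths that avoids these arcs contains a subpath from the last window to the first with no inner vertex in $S$.

The pairs of ends of these subpaths form a bipartite multigraph with maximum degree at most $d$. Split it into $d$ matchings and keep the $\lfloor\eta d\rfloor$ largest, where $\eta$ is given by Lemma~\ref{lem:link} with both of its parameters equal to $1$. By that lemma, the corresponding subpaths can be closed into arc-disjoint cycles with standard arcs of $S$. Hence $\frac\eta2\bigl(b(X_S)-O(\eps)d^2\bigr)\leq\nu(D[V'])=O(\eps)d^2$.
\end{proof}

\begin{claim}\label{c:nested}
If $S$ and $S'$ are disjoint strips in $V'$, then one of $X_S$ and $X_{S'}$ contains the other.
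\end{claim}
\begin{proof}
Let $X\subseteq V'$ satisfy $b(X)=O(\eps)d^2$. Divide a strip in $V'$ into consecutive blocks of $\lfloor d/100\rfloor$ vertices, ignoring a final remainder. Call a block {\it full\/} if all but at most an $\eps^{1/3}$-fraction of it lies in $X$, and {\it empty\/} if at most an $\eps^{1/3}$-fraction does. By the bound on $b(X)$, a block that is not full is followed by an empty one. So the full blocks come first and the empty blocks last, with at most one block between them.

Say that $X$ {\it cuts\/} the strip if at least $100$ blocks are full and at least $100$ are empty. In that case at least $0.45d^2$ standard arcs of the strip leave $X$. By (\ref{eq:b}), $X$ cannot cut both $S$ and $S'$. Note that $X$ cuts $S$ whenever it contains $A_S$ and avoids $B_S$.

In particular, $X_S$ does not cut $S'$. So the blocks near the middle of $S'$ are all full or all empty. Every vertex of $A_{S'}\cup B_{S'}$ therefore has more than $3d/4$ in-neighbors and more than $3d/4$ out-neighbors on one fixed side of $X_S$. It lies on that side itself, since otherwise moving it would decrease $b$. Thus $X_S$ contains all or none of $A_{S'}\cup B_{S'}$. The same holds with $S$ and $S'$ interchanged.

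If the answer is `none' both times, then $X_S\cup X_{S'}$ cuts both strips. If it is `all' both times, then $X_S\cap X_{S'}$ does. So, by symmetry, we may assume that $X_{S'}$ contains $A_S\cup B_S$ and $X_S$ avoids $A_{S'}\cup B_{S'}$. Then $X_S\cap X_{S'}$ is a candidate for $X_S$, and $X_S\cup X_{S'}$ is a candidate for $X_{S'}$. Submodularity gives $b(X_S\cap X_{S'})\leq b(X_S)$, and hence $X_S\subseteq X_{S'}$.
\end{proof}

Take a longest chain $\emptyset=X_0\subset X_1\subset\dots\subset X_m=V'$ in which all differences have at least $d$ vertices, and each $X_i$ with $0<i<m$ equals $X_{S_i}$ for some strip $S_i\subseteq V'$. Consider a difference $X_{i+1}\setminus X_i$, and remove from it the at most two strips that define $X_i$ and $X_{i+1}$. The remaining set $U$ has $\partial(U)\leq10d^2$, by (\ref{eq:b}) and Claim~\ref{c:small}. If $U$ contained a strip $S$, then Claim~\ref{c:nested} would give $X_i\cup A_S\subseteq X_S\subseteq X_{i+1}\setminus B_S$, and so a longer chain. By Claim~\ref{c:strip}, every difference therefore has at most $C'd$ vertices, where $C'$ depends only on $\eps$. By Claim~\ref{c:acyclic}, each difference can be ordered with $o(d^2)$ backward arcs.

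Now list the second half of $S_0$, then the differences in turn, and then the first half of $S_0$. Close the list into a cyclic order. Regard the standard arcs from the first half of $S_0$ to the second as passing forwards over the closing gap, and all other arcs as running along the list. Only $O(\eps)d^2$ backward arcs have an end in $S_0$. A backward arc within $V'$ over a gap of $X_{i+1}\setminus X_i$ enters $X_i$, enters $X_{i+1}$, or lies inside this difference. Hence each gap is passed backwards by $O(\eps)d^2$ arcs.

At most $\binom{d+1}{2}$ arcs pass the closing gap. By balance, each gap is therefore passed forwards by at most $(1/2+O(\eps))d^2$ arcs. It follows that $\partial(I)\leq(1/2+O(\eps))d^2$ for every interval $I$. A window meets at most two of the differences, so it spans $O(\eps)d^2$ arcs that go against its order. By Observation~\ref{obs:window}, each window is incident with $O(\sqrt\eps)d^2$ missing pairs. Since $\eps$ can be taken arbitrarily small, $(a)$ and $(b)$ follow.
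\end{proof}

\end{document}
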